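\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\e}{e}
\title{Normality of the Thue--Morse sequence along Hardy sequences:\\ the phase transition at $n\log n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\mathbf t$ be the Thue--Morse sequence and $f$ a positive function of polynomial growth from a Hardy field. We prove that $n\mapsto\mathbf t(\floor{f(n)})$ is normal if and only if $f(x)/(x\log x)\to\infty$. In particular, $\mathbf t$ is normal along $\floor{n\log^kn}$ exactly for $k>1$, which answers a question of Spiegelhofer. Functions of different growth rates above the threshold yield jointly normal sequences. For logarithmic frequencies the threshold is $x\log\log x$.
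\end{abstract}

\section{Introduction}
The Thue--Morse sequence $\mathbf t=01101001\ldots$ records the parity of the binary digit sum $s_2(n)$. Like every automatic sequence, it has only $O(T)$ subwords of length $T$~\cite{AS}. It is thus very far from being \emph{normal}, which for a sequence over an alphabet $\mathcal A$ means that every word of length $T$ has asymptotic frequency $|\mathcal A|^{-T}$. Sparse subsequences behave differently: by a theorem of Drmota, Mauduit and Rivat~\cite{DMR}, the sequence $n\mapsto\mathbf t(n^2)$ is normal.

Along the Piatetski-Shapiro sequences $\floor{n^c}$, Mauduit and Rivat~\cite{MR05} determined the frequencies of single letters for $1<c<7/5$. Deshouillers, Drmota and Morgenbesser~\cite{DDM} treated words of length two for $1<c<10/9$. Normality was proved by Spiegelhofer~\cite{S15} for $1<c<4/3$ and by M\"ullner and Spiegelhofer~\cite{MS} for $1<c<3/2$. For single letters, Spiegelhofer later reached $c<2$~\cite{S20} and the cubes~\cite{S23}.

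The proof in~\cite{S15} also applies to $\floor{f(n)}$ if $f''$ decreases regularly and
\[
x^{-1}\log^kx\ll_kf''(x)\ll x^{-2/3}/\log x\qquad\text{for all }k.
\]
The closing remark of that paper notes, with reference to~\cite{DDM}, that normality fails for $f(x)=x\log x$. It asks at which rate of growth the transition takes place, and whether $\mathbf t(\floor{n\log^kn})$ is normal for some $k$.

In this article we show that the transition takes place exactly at $x\log x$, and that there is no further obstruction in the whole range of polynomial growth. Thus $\mathbf t$ is normal along $\floor{n\log n\log\log n}$, for instance. We also prove that different growth rates give independent sequences. For example,
\[
n\mapsto\bigl(\mathbf t(\floor{n^\pi}),\ \mathbf t(\floor{n^2\log n}),\ \mathbf t(n^2),\ \mathbf t(\floor{n\log^2n})\bigr)
\]
is normal over $\{0,1\}^4$. The criterion covers all powers $x^c$ with $c>1$, and all real polynomials of degree at least two with positive leading coefficient.

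We write $\e(x)=\exp(2\pi ix)$, $\norm x$ for the distance from $x$ to $\ZZ$, and $[Y]=\ZZ\cap[1,Y]$. An event holds \emph{with high probability} (w.h.p.) if its probability is $1-o(1)$. Two probability laws are \emph{close} if their total variation distance is $o(1)$. Implied constants may depend on the functions, word lengths and exponents under consideration. Finitely many undefined terms of a sequence are ignored.

\section{The main results}
A \emph{Hardy field} is a field of germs at $+\infty$ of real functions that is closed under differentiation. The standard example consists of the functions built from $x$ and real constants by arithmetic operations, $\exp$ and $\log$. \emph{Logarithmic normality} is defined like normality, with the index $n$ given the weight $1/n$.

\begin{theorem}\label{thm:1}
Let $f_1,\ldots,f_r$ be positive functions of polynomial growth from a Hardy field, such that $f_{i+1}(x)/f_i(x)\to0$ for $1\le i<r$. The sequence
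\[
n\mapsto\bigl(\mathbf t(\floor{f_1(n)}),\ldots,\mathbf t(\floor{f_r(n)})\bigr)\in\{0,1\}^r
\]
is normal if and only if $f_r(x)/(x\log x)\to\infty$. It is logarithmically normal if and only if $f_r(x)/(x\log\log x)\to\infty$.
\end{theorem}

The second theorem needs no Hardy field. For $D=2$, its hypothesis is the regularity condition of~\cite{S15}, without the two growth restrictions quoted above.

\begin{theorem}\label{thm:2}
Let $D\ge2$, and let $f\in C^D[x_0,\infty)$ satisfy
\begin{equation}\label{eq:doubling}
0<f^{(D)}(x)/2\le f^{(D)}(y)\le f^{(D)}(x)\qquad\text{for }x_0\le x\le y\le2x.
\end{equation}
Then $n\mapsto\mathbf t(\floor{f(n)})$ is normal if and only if $f(x)/(x\log x)\to\infty$.
\end{theorem}

Both theorems follow from two correlation estimates. Put $g(z)=(-1)^{s_2(\floor z)}$ for $z\ge0$. For real $z,\beta$, an integer $W\ge1$ and $S\subseteq\{0,\ldots,T-1\}$, define
\[
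g_W(z)=\prod_{0\le l<W}(-1)^{\floor{z/2^l}},\qquad G^S_{W,\beta}(z)=\prod_{\ell\in S}g_W(z+\ell\beta).
\]
Let $\Gamma_{S,W}(\beta)$ be the mean value of the $2^W$-periodic function $G^S_{W,\beta}$. If $|S|$ is even and $\beta\ge0$, the digits of index at least $W$ cancel in such a product, unless $(z,z+T\beta]$ contains a multiple of $2^W$. Hence $\Gamma_S=\lim_{W\to\infty}\Gamma_{S,W}$ exists, and
\begin{equation}\label{eq:trunc}
|\Gamma_S(\beta)-\Gamma_{S,W}(\beta)|\le2T\beta2^{-W}.
\end{equation}
Changing $\beta$ by $\eta>0$ changes $\floor{z+\ell\beta}$ for a proportion at most $\ell\eta$ of all $z$, so $\Gamma_S$ is Lipschitz continuous.

Our \emph{standing assumptions} are as follows. Either $f_1,\ldots,f_r$ are as in Theorem~\ref{thm:1} and $f_r(x)/x\to\infty$, or $r=1$ and $f_1$ is as in Theorem~\ref{thm:2}. We write $f=f_1$. The real parameter $N$ tends to infinity along a sequence on which $f(N)=N^{c+o(1)}$, where $c\ge1$ is fixed. Finally, $S_1,\ldots,S_r\subseteq\{0,\ldots,T-1\}$, $S_1\ne\emptyset$, and
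\[
F(n)=\prod_{i=1}^r\prod_{\ell\in S_i}g\bigl(f_i(n+\ell)\bigr).
\]

\begin{proposition}\label{prp:slow}
If $c=1$ and all $|S_i|$ are even, then
\[
\sum_{N<n\le2N}F(n)=\int_N^{2N}\prod_{i=1}^r\Gamma_{S_i}\bigl(f_i'(x)\bigr)\,dx+o(N).
\]
\end{proposition}

\begin{proposition}\label{prp:fast}
If $c>1$, then $\sum_{N<n\le2N}F(n)=o(N)$.
\end{proposition}

Section~\ref{sec:aux} collects the lemmas, of which Lemmas~\ref{lem:unif} and~\ref{lem:elim} are the central ones, and ends with an outline of the argument. The propositions and theorems are proved in Section~\ref{sec:proof}.

\section{Auxiliary results}\label{sec:aux}
All cancellation comes from the following estimate~\cite[Theorem A]{K}.

\begin{lemma}[Konieczny]\label{lem:K}
For each $s\ge2$ there is $\eta>0$ such that the Gowers norm of order $s$ of $g$ on $\{0,\ldots,M-1\}$ is $O(M^{-\eta})$.
\end{lemma}

The \emph{cut norm} of a function $\Phi$ on $[B]^k$ is the maximum of
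\[
\bigl|\EE_{t\in[B]^k}\Phi(t)b_1(t)\cdots b_k(t)\bigr|
\]
over all functions $b_j:[B]^k\to[-1,1]$ such that $b_j$ does not depend on $t_j$. Given $k\ge2$, $B$, $W$ and $S$, let $\Omega(z,\beta)$ be the cut norm of $t\mapsto G^S_{W,\beta}(z+t_1+\cdots+t_k)$, and let $\overline\Omega(\beta)$ be its mean value over $z$. Since $\Omega(z,\beta)$ depends only on the residues $\floor{z+\ell\beta}\bmod2^W$, the function $\overline\Omega$ is Lipschitz continuous.

\begin{lemma}\label{lem:unif}
There is a function $\omega(B)\to0$, depending only on $k$ and $T$, such that
\[
\frac1B\int_b^{b+B}\overline\Omega(\beta)\,d\beta\le\omega(B)
\]
whenever $S\ne\emptyset$, $2^W\ge B$ and $b\in\RR$. If $|S|\ge2$ is even and $b\ge0$, the same bound holds with $|\Gamma_S|$ in place of $\overline\Omega$.
\end{lemma}

\begin{proof}
In this proof $B\to\infty$, and all estimates are uniform in $z$, $\beta$ and $W$. Put $B'=\floor{\sqrt B}$. Fix $s\ge2$ and nonzero integers $a_1,\ldots,a_s$. We claim that the function $w\mapsto g_W(z+\sum a_iw_i)$ on $[B']^s$ has cut norm $o(1)$.

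The integer parts of its arguments lie in an interval $I$ of $O(B')$ integers, which we embed in $\ZZ/M\ZZ$ with $M=3|I|$. The interval $I$ is a disjoint union of intervals $[m2^j,(m+1)2^j)$ with $j\le W$, at most two of each length. On each of them, $g_W$ is up to sign a translate of $g|_{[0,2^j)}$. Lemma~\ref{lem:K} and the triangle inequality give
\[
\norm{g_W1_I}_{U^s(\ZZ/M\ZZ)}\ll\sum_{2^j\le M}2^{-j\eta}(2^j/M)^{(s+1)/2^s}=o(1).
\]
Take $a_iw_i\in\ZZ/M\ZZ$ as new variables, and extend the functions $b_i$ by zero. Applying the Cauchy--Schwarz inequality once in each variable bounds the cut norm by $(M/B')^s\norm{g_W1_I}_{U^s(\ZZ/M\ZZ)}$. This proves the claim.

For suitable functions $b_i(j,t)$ not depending on $t_i$, we have
\[
\EE_{j\in[B]}\Omega(z,\beta+j)=\EE_{j,t}\prod_{\ell\in S}g_W(z+\ell\beta+\ell j+t_1+\cdots+t_k)\prod_{i=1}^kb_i(j,t).
\]
Extend each $b_i$ by zero in the variables on which it depends. Fix $\ell_0\in S$. Introduce variables $w_1,\ldots,w_k$ and $v_\ell$, $\ell\in S\setminus\{\ell_0\}$, ranging over $[B']$, and substitute
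\[
j\to j+\sum_\ell v_\ell,\qquad t_1\to t_1+w_1-\sum_\ell\ell v_\ell,\qquad t_i\to t_i+w_i\quad(i\ge2).
\]
This changes the average by $O(B'/B)$. Now fix $j,t$ and average over the new variables. The factor with index $\ell\ne\ell_0$ does not depend on $v_\ell$, and $b_i$ does not depend on $w_i$. In the factor with index $\ell_0$, every new variable has a nonzero coefficient. By the claim, the average is $o(1)$.

Integration over $z$ and over $\beta\in[b-1,b]$ gives the first assertion. The second follows from $|\Gamma_{S,W}|\le\overline\Omega$ on letting $W\to\infty$.
\end{proof}

The next three lemmas concern polynomials. We use Weyl's inequality in the following form, which is the case of the circle and of equal side lengths in~\cite[Theorem 8.6 and the erratum]{GT}. Let $\varphi=\sum\alpha_\nu x^\nu$ be a real polynomial of degree at most $D$ in $k$ variables, and let $0<\delta<1/2$. Suppose that the average of $\e(\varphi)$ over a cube of $U^k$ integer points in $[0,U]^k$ has modulus at least $\delta$. Then some integer $1\le m\le\delta^{-C}$ satisfies $\norm{m\alpha_\nu}\le\delta^{-C}U^{-|\nu|}$ for all $\nu\ne0$, where $C=C(D,k)$.

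\begin{lemma}\label{lem:weyl}
For $D\ge1$ and $k\ge0$ there is $0<\sigma<1$ with the following property. Let $u\in[U]$ and $h\in[U^2]^k$ be uniform and independent, and let $X\ge2$. Let $\varphi(u,h)$ be a real polynomial of degree at most $D$, in which the coefficient $\alpha$ of the monomial $u$ satisfies $\norm{m\alpha}\ge X/U$ for $1\le m\le X$. Then
\[
\EE\e(j\varphi)\ll X^{-\sigma}\quad(1\le j\le X^{1/2}),\qquad\PP(\norm\varphi\le\tau)\ll\tau+X^{-\sigma}\quad(\tau>0).
\]
\end{lemma}

\begin{proof}
Write $h=h'+Uh''$ with $h'\in[U]^k$ and $h''\in\{0,\ldots,U-1\}^k$. This does not change $\alpha$. The first bound follows from Weyl's inequality for $j\varphi$, with $\delta^{-C}=X^{1/3}$. The second follows from the Erd\H os--Tur\'an inequality, after decreasing $\sigma$.
\end{proof}

For $0<\eps<1/2$, let $\chi_\eps(x)=\max(0,1-\norm x/\eps)$. Its Fourier coefficients are nonnegative and satisfy
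\begin{equation}\label{eq:tent}
\widehat\chi_\eps(0)=\eps,\qquad\sum_m\widehat\chi_\eps(m)=1,\qquad\sum_{|m|>X}\widehat\chi_\eps(m)\ll\frac1{\eps X}.
\end{equation}

\begin{lemma}\label{lem:mult}
For $d,s\ge1$ there is $C$ with the following property. Let $\gamma_1,\ldots,\gamma_s\in\RR$ and $0<\eps<1/2$, and let $R\ge\eps^{-C}$ be an integer. There is a random integer $q\in[R]$, whose law depends only on these data, such that always $\norm{q^d\gamma_\nu}\le\eps$ for all $\nu$, and
\[
\PP(\norm{q\theta}\le\tau)\ll\tau+\eps^{-C}X^{-1/C}
\]
for all $\tau>0$, $X\ge2$ and $\theta\in\RR$ satisfying
\[
\begin{cases}
\norm{m\theta}\ge X/R\ \text{ for }1\le m\le X,&\text{if }d\ge2,\\
\norm{m\theta+\sum m_\nu\gamma_\nu}\ge X/R\ \text{ for }1\le m\le X,\ |m_\nu|\le X,&\text{if }d=1.
\end{cases}
\]
\end{lemma}

\begin{proof}
By a classical theorem of Vinogradov (see~\cite{Sch}), there is $C_0=C_0(d)$ such that for every real $\gamma$ and every $0<\eps<1/2$, some $1\le q\le\eps^{-C_0}$ satisfies $\norm{q^d\gamma}\le\eps$. A simultaneous version follows by induction: choose $q'$ for $\gamma_1,\ldots,\gamma_{s-1}$ with accuracy $\eps^{1+dC_0}$, then choose $q''$ for $(q')^d\gamma_s$, and take $q'q''$. Thus any $s$ real numbers admit a solution $q\le R_0=\eps^{-C_1}$ with accuracy $\eps/2$, where $C_1=C_1(d,s)$.

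Apply this to the numbers $j^d\gamma_\nu$, for each $j\le R/R_0$. Each product $jq$ arises at most $R_0$ times. Therefore $w(q)=\prod_\nu\chi_\eps(q^d\gamma_\nu)$ has mean value $\gg\eps^{2C_1}$ on $[R]$. We choose $q$ with probability proportional to $w(q)$.

Let $1\le j\le X^{1/2}$. By~\eqref{eq:tent}, the mean value of $w(q)\e(jq\theta)$ on $[R]$ is a convex combination of the mean values of $\e(jq\theta+q^d\sum m_\nu\gamma_\nu)$. If $d\ge2$, each of these is $O(X^{-\sigma})$ by Lemma~\ref{lem:weyl}. If $d=1$, those with all $|m_\nu|\le X$ are $O(1/X)$, and the others have total weight $O(1/(\eps X))$. In both cases $\EE\e(jq\theta)\ll\eps^{-2C_1-1}X^{-\sigma}$. The Erd\H os--Tur\'an inequality finishes the proof.
\end{proof}

The following lemma samples an interval by multidimensional progressions on which each of $O(\log H)$ given polynomials is almost constant modulo $1$ in some direction. The dimension is bounded, and a given linear phase keeps oscillating in each of these directions.

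\begin{lemma}\label{lem:elim}
Let $D,C_0\ge1$ be integers and $0<\mu\le1/10$. There are $K\ge1$ and $0<\delta\le1$ with the following property. Let $H$ be a large perfect square, and let $P_1,\ldots,P_{C_0}$ be real polynomials of degree at most $D$. Let $\cP$ be a nonempty set of polynomials $2^{-l}P_j$, with integers $0\le l\le C_0\log H$. Assume that $\beta\in\RR$ satisfies
\begin{equation}\label{eq:dioph}
\norm{m_0\beta+m_1p'(0)}\ge H^{-1/4}\qquad(p\in\cP,\ 0<|m_0|\le H^\mu,\ |m_1|\le H^\mu).
\end{equation}
Put $Y=\lceil H^{\delta/2}\rceil^2$. Then there is a random affine form
\[
A(y)=a+Q_0y_0+\cdots+Q_Ky_K,
\]
with integers $a\ge0$ and $Q_i\ge1$, such that the following hold.
\begin{enumerate}[(1)]
\item\label{it:A1} We have $A(Y,\ldots,Y)\ll H$, and the law of $Q_0$ does not depend on $\beta$ or on the polynomials. If $y\in[Y]^{K+1}$ is uniform and independent of $A$, the law of $A(y)$ is close to that of the sum of two independent uniform elements of $[H]$.
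\item\label{it:A2} For each $p\in\cP$ there is $1\le i\le K$ such that $\norm\alpha\le Y^{-D-1}$ for every coefficient $\alpha$ of $p(A(y))$ at a monomial containing $y_i$.
\item\label{it:A3} W.h.p., $\norm{mQ_i\beta}\ge Y^{-1/4}$ for all $1\le i\le K$ and $1\le m\le Y^\mu$.
\end{enumerate}
All estimates are uniform in $\beta$ and in the polynomials, as $H\to\infty$.
\end{lemma}

\begin{proof}
A \emph{scale} is a number $\lceil H^{\delta/2}\rceil^2$ with a fixed exponent $\delta>0$. A \emph{frame} consists of a scale $Y=U^2$, a random form $A$ in $y_0,\ldots,y_k$ satisfying~(\ref{it:A1}), degrees $d_1,\ldots,d_k\in\{0,\ldots,D\}$, and a decomposition $\cP=\cP_1\cup\cdots\cup\cP_k$ into possibly empty sets, subject to two conditions.
\begin{itemize}
\item[(F)] If $p\in\cP_i$, then $\norm\alpha\le Y^{-D-1}$ for every coefficient $\alpha$ of $p\circ A$ at a monomial of degree greater than $d_i$ in $y_i$.
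\item[(G)] W.h.p., $\norm{Q_i(m_0\beta+m_1p'(a))}\ge Y^{-1/4}$ for all $1\le i\le k$, $p\in\cP$, $0<|m_0|\le Y^\mu$ and $|m_1|\le Y^\mu$, where only $m_1=0$ is considered if $d_i=0$.
\end{itemize}
By~\eqref{eq:dioph}, the data $Y=H$, $A=y_0+y_1$, $d_1=D$ form a frame. We need a frame all of whose degrees are zero.

We will show how to replace one variable of degree $d\ge1$ by finitely many variables of degree $d-1$. Such a step decreases the vector $(\#\{i:d_i=D\},\ldots,\#\{i:d_i=1\})$ lexicographically, so the process terminates. The number of new variables and the exponent of the new scale will depend only on $D,C_0,\mu,k$, the degrees and the old exponent. The number of steps therefore depends only on $D$, $C_0$ and $\mu$.

\emph{The construction.} After renumbering, assume that $d=d_k\ge1$. Let $s$ be the number of monomials of degree at most $D$ in $y_0,\ldots,y_{k-1}$. Let $X$ be a sufficiently small fixed power of $Y$, and let $Z$ be a scale whose exponent is sufficiently small compared with that of $X$. Put $R=\lceil X^{s+3}\rceil$ and $\eps=Z^{-D-3}$. In particular, $X\le Y^{\mu/2}$, $Z\le X$ and $RZ\le Y^{1/4}$.

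Dividing the range of $l$ into intervals of length $\log_2Z$, we find $p_1,\ldots,p_J\in\cP$ such that each $p\in\cP$ equals $bp_j$ for some $j$ and some integer $1\le b\le Z$. Here $J$ is bounded, and by allowing repetitions we take it to be a constant.

Choose $u\in[U]$ and $h=(h_0,\ldots,h_k)\in[Y]^{k+1}$ uniformly, independently of each other and of $A$. Let $\Pi_j(y_0,\ldots,y_{k-1})$ be the coefficient of $y_k^d$ in $p_j\circ A$. Let $\gamma_{j,1},\ldots,\gamma_{j,s}$ be the coefficients of
\[
u^d\,\Pi_j(h_0+uy_0,\ldots,h_{k-1}+uy_{k-1}),
\]
viewed as a polynomial in $y$. Given $(A,u,h)$, choose $q_j\in[R]$ by applying Lemma~\ref{lem:mult} to these coefficients, independently for $1\le j\le J$. The law of $q_j$ does not involve $h_k$. The new frame has scale $Z$ and form
\begin{equation}\label{eq:subst}
A^*(y)=A\Bigl(h_0+uy_0,\ldots,h_{k-1}+uy_{k-1},\ h_k+u\sum_{j=1}^Jq_jy_{k-1+j}\Bigr).
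\end{equation}
For $i<k$ we keep $d_i$ and $\cP_i$. The variable $y_{k-1+j}$ receives the degree $d-1$ and those $p\in\cP_k$ that equal $bp_j$ with $b\in[Z]$.

\emph{Verification of~(\ref{it:A1}).} The new coefficient of $y_0$ is $uQ_0$. For $y\in[Z]^{k+J}$, the shifts added to the $h_i$ in~\eqref{eq:subst} are $O(URZ)=o(Y)$, which gives the size bound. Condition first on everything except $h_k$: removing the last shift changes the law of the argument of $A$ by $o(1)$. The remaining shifts are independent of $h$ and can be removed in the same way. Hence the law of $A^*(y)$ is close to that of $A(h)$.

\emph{Verification of~(F).} For $p\in\cP_i$, write $p\circ A=I+E+P$. Here $I$ has integer coefficients, $E$ has coefficients of modulus at most $Y^{-D-1}$, and $P$ consists of the terms of degree at most $d_i$ in $y_i$. The substitution in~\eqref{eq:subst} has integer coefficients of size $O(Y)$. It keeps $I$ integral, and turns $E$ into a polynomial with coefficients $O(1/Y)$.

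If $i<k$, the degree of $P$ in $y_i$ does not increase. If $i=k$ and $p=bp_j$, then $P$ becomes a polynomial of degree at most $d$ in $y_{k-1+j}$. Its terms of degree $d$ in this variable have the coefficients $bq_j^d\gamma_{j,\nu}$, which are within $Z\eps=Z^{-D-2}$ of integers. This gives (F) at scale $Z$.

\emph{Verification of~(G).} Fix $A$ for which the inequalities in (G) hold. Write $\theta_i=uQ_i(m_0\beta+m_1p'(A(h)))$, where $m_0\ne0$, and $m_1=0$ if $d_i=0$. We claim that w.h.p., for all $p\in\cP$ and $j\le J$,
\begin{align}
\norm{\theta_i}&\ge Z^{-1/4}&&(1\le i<k,\ |m_0|,|m_1|\le Z^\mu),\label{eq:Ga}\\
\norm{\theta_k}&\ge X^{-s-2}&&(|m_0|,|m_1|\le X),\label{eq:Gb}\\
\Bigl\lVert m_0uQ_k\beta+\sum_{\nu=1}^sm_\nu\gamma_{j,\nu}\Bigr\rVert&\ge X^{-s-2}&&(\text{if }d=1;\ |m_0|,\ldots,|m_s|\le X).\label{eq:Gc}
\end{align}
Each expression inside $\norm\cdot$ is a polynomial of degree at most $D$ in $(u,h)$. Its coefficient at the monomial $u$ is one of the numbers occurring in (G), with multipliers bounded by $X$. For~\eqref{eq:Gc}, this holds because one of the $\gamma_{j,\nu}$ equals $u\Pi_j(h_0,\ldots,h_{k-1})$, where $\Pi_j(0)=Q_kp_j'(a)$, and all the others are divisible by $u^2$.

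By (G), Lemma~\ref{lem:weyl} applies with $Y^{\mu/2}$ in place of $X$. Summing over all choices, we see that the claim fails with probability
\[
\ll\bigl(Z^{2\mu-1/4}+X^{-1}+X^{s+1}Y^{-\sigma\mu/2}\bigr)\log H=o(1).
\]

The constant term of $A^*$ is $A(h)$, so~\eqref{eq:Ga} is condition (G) for the old variables. For the new variables we need $\norm{q_j\theta_k}\ge Z^{-1/4}$, where $|m_0|,|m_1|\le Z^\mu$, and $m_1=0$ if $d=1$. By~\eqref{eq:Gb} if $d\ge2$, and by~\eqref{eq:Gc} if $d=1$, Lemma~\ref{lem:mult} applies to $\theta_k$ with $X^{1/2}$ in place of $X$. The probability of a failure is therefore
\[
\ll Z^{2\mu}\bigl(Z^{-1/4}+\eps^{-C}X^{-1/(2C)}\bigr)\log H=o(1).\qedhere
\]
\end{proof}

We turn to the functions $f_i$. The elements of a Hardy field are eventually monotone and of constant sign. We may enlarge the field so that it contains $\RR$, $x$, $\log x$ and $\log\log x$ (see~\cite{B}). Every nonzero element $h$ then has an \emph{exponent}
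\[
b=\lim_{x\to\infty}\frac{xh'(x)}{h(x)}=\lim_{x\to\infty}\frac{\log|h(x)|}{\log x}\in[-\infty,\infty].
\]
If $b$ is finite, then $h\asymp h(N)$ on $[N,3N]$. If moreover $h\to\infty$, then $h'$ is positive and has exponent $b-1$. This is immediate for $b>0$. For $b=0$ it holds because $h'=o(h/x)$ and $h'$ is not integrable.

\begin{lemma}\label{lem:f}
Under the standing assumptions, there are an integer $D\ge\max(2,c)$ and numbers $c=c_1\ge\cdots\ge c_r\ge1$ such that, uniformly on $[N,3N]$,
\[
|f_i^{(j)}|\le N^{c_i-j+o(1)}\quad(j\le D),\qquad f_i^{(j)}=N^{c_i-j+o(1)}\quad(j\le\max(2,\lceil c_i\rceil)).
\]
On this interval $f_i^{(D)}$ is monotone and $f''\asymp f''(N)$. Furthermore, $f'\to\infty$. If $f(x)/(x\log x)\to\infty$, then $xf''(x)\to\infty$; otherwise $xf''(x)$ is bounded.
\end{lemma}

\begin{proof}
In the Hardy case, let $c_i$ be the exponent of $f_i$, and let $D=\max(2,\lceil c\rceil)$. The upper bounds follow from $x|h'(x)|\ll\max_{[x/2,2x]}|h|$, which holds since $|h'|$ is monotone. The equalities follow inductively from the preceding paragraph, because $f_i^{(j)}\to\infty$ for $j<\max(2,\lceil c_i\rceil)$.

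Now assume~\eqref{eq:doubling}. As in~\cite{S15}, iteration gives $xf^{(D)}(x)\le2yf^{(D)}(y)$ for $x\le y$. Hence $1/x\ll f^{(D)}(x)\ll1$ and $f^{(D-1)}\to\infty$. Integration gives, for large $x$,
\[
xf^{(D)}(x)\ll f^{(D-1)}(x)\ll xf^{(D)}(x)\log x,\qquad f^{(D-1)}(2x)\ll f^{(D-1)}(x).
\]
Further integrations yield $f^{(j)}(x)\asymp x^{D-1-j}f^{(D-1)}(x)$ for $j<D$. The estimates on $[N,3N]$ follow.

In both cases, $xf''(x)$ is bounded or tends to infinity. Two integrations give the last assertion.
\end{proof}

\begin{lemma}\label{lem:sublevel}
Let $h_1,\ldots,h_r$ be positive elements of a Hardy field, with finite exponents and $h_{i+1}/h_i\to0$. For each $\eps>0$ there is $\kappa>0$ such that, for large $N$, every nontrivial real combination $\psi=\sum\theta_ih_i$ has at most $r-1$ zeros in $[N,3N]$ and satisfies
\[
|\psi(x)|\ge N^{-\eps}\max_i|\theta_i|h_i(N)
\]
for all $x\in[N,3N]$ outside a set of measure at most $N^{1-\kappa}$.
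\end{lemma}

\begin{proof}
The case $r=1$ is clear. For $r>1$ we may divide by $h_r$, and so assume that $h_r=1$ and $\max|\theta_i|h_i(N)=1$. For $i<r$ we then have $h_i\to\infty$ and $h_i'=x^{-1+o(1)}h_i$. By l'H\^opital's rule, the induction hypothesis applies to $h_1',\ldots,h_{r-1}'$. Rolle's theorem gives the bound on the number of zeros.

If $|\theta_i|h_i(N)\le N^{-\eps/4}$ for all $i<r$, then $|\psi|\ge1/2$. Otherwise $|\psi'|\ge N^{-1-\eps/2}$ outside a set of measure $N^{1-\kappa'}$, and $\psi$ is monotone on each of at most $r-1$ intervals. Then $|\psi|\le N^{-\eps}$ only on a set of measure at most $N^{1-\kappa'}+2rN^{1-\eps/2}$.
\end{proof}

From now on, probabilities involving $n$ refer to a uniformly chosen integer $n\in(N,2N]$. We use van der Corput's derivative test~\cite[Theorems 5.9, 5.11, 5.13]{T}: if $k\ge2$, $\psi\in C^k$ and $\Lambda\le|\psi^{(k)}|\le\Lambda N^{o(1)}$ on $[N,2N]$, then
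\begin{equation}\label{eq:vdc}
|\EE\e(\psi(n))|\le N^{o(1)}\bigl(\Lambda^{1/(2^k-2)}+N^{-2^{2-k}}\Lambda^{-1/(2^k-2)}\bigr).
\end{equation}
Suppose that $N^{-3/2}\le\Lambda\le N^{-\eps}$. Applying~\eqref{eq:vdc} to $m\psi$ for $m\le N^{\eps/2}$, and then the Erd\H os--Tur\'an inequality, we see that $\psi(n)$ has discrepancy $O(N^{-\kappa})$ modulo $1$, with $\kappa=\kappa(k,\eps)>0$.

\begin{lemma}\label{lem:conc}
Under the standing assumptions the following hold, and they remain true with $n+\ell$ in place of $n$, for $0\le\ell<T$.
\begin{enumerate}[(a)]
\item If $|\Theta|N^{c-1}=N^a$ with $0\le a\le1$, then for all $\tau>0$
\[
\PP(\norm{\Theta f'(n)}\le\tau)\le N^{o(1)}(\tau+N^{a-1}).
\]
\item For $0<\eps\le1/4$ there is $\kappa>0$ with the following property. Let $\varphi=\sum\Theta_if_i'$ and $M_i=|\Theta_i|N^{c_i-1}$, where $\max M_i\ge1$. Assume that $M_i\le N^{1-2\eps}$ for all $i$ with at most one exception, and that $|\Theta_i|\le N^{-\eps}$ for the exceptional index. Then $\PP(\norm{\varphi(n)}\le N^{-\eps})\ll N^{-\kappa}$.
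\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume $\tau<1$. On $[N,3N]$, the monotone function $\Theta f'$ comes within $\tau$ of at most $N^{a+o(1)}$ integers. Each of them accounts for at most $\tau N^{1-a+o(1)}+1$ values of $n$.

(b) Write $\max M_i=N^a$, and suppose first that $a\le1-\eps$. Then $|\varphi'|\le N^{-\eps+o(1)}$, so $\norm{\varphi(n)}\le N^{-\eps}$ implies $\norm\varphi\le N^{-\eps/2}$ on $[n,n+1]$. Apply Lemma~\ref{lem:sublevel} to $h_i=f_i''$, which is permitted by l'H\^opital's rule. (If $r=1$, Lemma~\ref{lem:f} suffices.) We find that $\varphi$ is monotone on each of at most $r$ intervals, and that $|\varphi'|\ge N^{a-1-\eps/4}$ outside a set of measure $N^{1-\kappa'}$. Since $|\varphi|\le N^{a+o(1)}$, the set where $\norm\varphi\le N^{-\eps/2}$ has measure at most $N^{1-\kappa'}+N^{1-\eps/4+o(1)}$.

If $a>1-\eps$, the exceptional term, with index $i$ say, dominates the others by a factor $N^\eps$, and $a+\eps\le c_i-1$. Put $k=\lceil a+\eps\rceil$, so that $2\le k\le\lceil c_i\rceil-1$. By Lemma~\ref{lem:f}, $|\varphi^{(k)}|=N^{a-k+o(1)}$, where $-1-\eps<a-k\le-\eps$. The discrepancy bound following~\eqref{eq:vdc} applies.
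\end{proof}

\noindent\textbf{Idea of the proof.}
For $c=1$ we follow the scheme of~\cite{S15}: discard the high digits, linearize on short intervals, and use equidistribution modulo $2^W$. In~\cite{S15}, the slopes $f'(n)$ are then averaged over a whole interval $[0,2^{\lambda'})$. Lemma~\ref{lem:unif} gives cancellation on \emph{every} long interval of slopes. The interval $f'([N,2N])$ is long exactly when $Nf''(N)\to\infty$, and this produces the threshold.

For $c>1$ there may be far more digit patterns than values of $n$. We keep a bounded window of digits of $f$, at a position where $f$ is locally linear. We then construct a progression of bounded dimension on which every other digit is independent of some coordinate. These digits are absorbed into the functions $b_j$ of a cut norm, and Lemma~\ref{lem:unif} applies to the window.

Removing digits block by block, and finishing with a Gowers norm, is Spiegelhofer's method for linear sequences~\cite{S20,S23}, which builds on work of Mauduit and Rivat~\cite{MR09}. Lemma~\ref{lem:elim} makes it work in any degree, by a splitting of variables reminiscent of the diagonalization arguments of Brauer and Birch.

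\section{Proof of the theorems}\label{sec:proof}

\begin{proof}[Proof of Proposition~\ref{prp:slow}]
On $[N,3N]$ we have $f_i'=N^{o(1)}$ and $f_i''=N^{-1+o(1)}$. Choose $W=W(N)$ such that $2^W=N^{o(1)}$ and $f_i'=o(2^W)$ there. Put $H=\floor{N^{1/4}}$ and $\beta_i=f_i'(n)$.

By Lemma~\ref{lem:conc}(b), there is $\kappa_1>0$ such that w.h.p.\ $\norm{\sum m_i\beta_i}>N^{-1/8}$ for all nonzero integer vectors with $|m_i|\le N^{\kappa_1}$. Fix such an $n$. Then $\norm{2^{-W}\sum m_i\beta_i}\ge2^{-W}N^{-1/8}$. Put $z_i=f_i(n)+h\beta_i$. By the Erd\H os--Tur\'an--Koksma inequality, the points $2^{-W}(z_1,\ldots,z_r)$, $h\in[H]$, have discrepancy $O(N^{-\kappa_2})$ modulo $1$, for some $\kappa_2>0$.

Consequently, for all but $o(H)$ values of $h$, none of the numbers $z_i+\ell\beta_i$ is within $N^{-1/3}$ of an integer, and none of the intervals $(z_i,z_i+T\beta_i]$ contains a multiple of $2^W$. Taylor's formula gives $f_i(n+h+\ell)=z_i+\ell\beta_i+O(N^{-1/2+o(1)})$. Since all $|S_i|$ are even, these $h$ satisfy
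\[
F(n+h)=\prod_{i=1}^rG^{S_i}_{W,\beta_i}(z_i).
\]
The cube $[0,2^W)^r$ splits into $N^{o(1)}$ boxes on which the right hand side is constant. The discrepancy bound and~\eqref{eq:trunc} therefore yield
\[
\frac1H\sum_{h\in[H]}F(n+h)=\prod_{i=1}^r\Gamma_{S_i}(f_i'(n))+o(1).
\]
We sum over $n$. Since the $\Gamma_{S_i}$ are Lipschitz continuous and $f_i''\to0$, the sum may be replaced by the integral.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:fast}]
Let $D$ be as in Lemma~\ref{lem:f}, and put
\[
L=\log_2N,\quad\rho=\frac{\min(c-1,1)}{rT+8},\quad\eta=\min\Bigl(\rho,\frac1{4D}\Bigr),\quad\eps=\frac\eta{40},\quad H=\lceil N^{\eta/2}\rceil^2.
\]
The $rT+1$ integers $\floor{(c-1-(j+3)\rho)L}$, $0\le j\le rT$, are called \emph{candidates}. If $|l-\lambda|\le\rho L$ for a candidate $\lambda$, then
\begin{equation}\label{eq:central}
N^{2\rho}\le2^{-l}N^{c-1}\le2N^{1-4\rho}\qquad\text{and}\qquad2^{-l}\le2N^{-4\rho}.
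\end{equation}
For $N\le x\le3N-T$, the number $F(x)$ is the product of the \emph{digits}
\[
(-1)^{\floor{f_i(x+\ell)/2^l}}\qquad(1\le i\le r,\ \ell\in S_i,\ 0\le l\le(c+1)L).
\]
Relative to a candidate $\lambda$, the digit $(i,\ell,l)$ is \emph{near} if $i=1$ and $|l-\lambda|\le\rho L$, and \emph{far} otherwise.

\medskip\noindent\emph{Step 1: the position of the window.}
Let $\kappa$ be given by Lemma~\ref{lem:conc}(b) for $\eps/2$. Fix $0<\mu\le1/10$ so small that $M=H^\mu$ satisfies $M\le N^{\min(\eps,\kappa)/4}$. We say that $(i,\ell)$ \emph{spoils} the candidate $\lambda$ if
\begin{equation}\label{eq:spoil}
\norm{m_02^{-\lambda}f'(n+\ell)+m_12^{-l-1}f_i'(n+\ell)}\le2H^{-1/4}
\end{equation}
for some far digit $(i,\ell,l)$ and some $0<|m_0|\le M$, $|m_1|\le M$.

Suppose that $l\ge\eps L$ or $m_1=0$. If $i\ge2$, then Lemma~\ref{lem:conc}(b) applies by~\eqref{eq:central}. If $i=1$, then $|l-\lambda|>\rho L$ implies
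\[
2^{-\lambda-1}\le|m_02^{-\lambda}+m_12^{-l-1}|\le N^{-\eps/2},
\]
and the lemma applies again. So the probability that some relation~\eqref{eq:spoil} of this kind holds is $O(M^2LN^{-\kappa})=o(1)$.

Next, suppose that $(i,\ell)$ spoils two candidates $\lambda\ne\lambda'$, through relations with $l,l'<\eps L$ and $m_1,m_1'\ne0$. Multiply these relations by $m_1'2^{l+1}$ and $m_12^{l'+1}$ respectively, and subtract. This eliminates the terms containing $f_i'$ and gives
\[
\norm{\Theta f'(n+\ell)}\le N^{-8\eps},\qquad\Theta=b2^{-\lambda}-b'2^{-\lambda'},
\]
with integers $0<|b|,|b'|\le N^{2\eps}$. Since $|\lambda-\lambda'|\ge\rho L-1$, we have $1\le|\Theta|N^{c-1}\le N^{1-3\rho}$. By Lemma~\ref{lem:conc}(a), the probability that this occurs for some $b,b'$ is at most $N^{4\eps+o(1)}(N^{-8\eps}+N^{-3\rho})=o(1)$.

Hence w.h.p.\ each of the at most $rT$ pairs $(i,\ell)$ spoils at most one candidate, and we can choose an unspoiled candidate $\lambda=\lambda(n)$. Put $\beta=2^{-\lambda}f'(n)$. Let $P_{i,\ell}(h)$ be the Taylor polynomial of degree $D$ of $f_i(n+\ell+h)$ at $h=0$, and let
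\[
\cP=\{2^{-l-1}P_{i,\ell}:(i,\ell,l)\text{ far}\}.
\]
This set is nonempty, since digits with $l=0$ are far. Condition~\eqref{eq:dioph} holds, because $M2^{-\lambda}|f'(n+\ell)-f'(n)|\le N^{-3\rho}\le H^{-1/4}$.

The function $f_i^{(D)}$ is monotone and bounded by $N^{o(1)}$. Its oscillation on $[n,n+N^{1/3}]$ therefore has mean value at most $N^{-2/3+o(1)}$, and w.h.p.\ it is at most $N^{-1/2}$. Since $H^D\ll N^{1/4}$, we then have
\begin{equation}\label{eq:taylor}
|f_i(n+\ell+h)-P_{i,\ell}(h)|\le1\qquad(0\le h\ll H).
\end{equation}

Call $n$ \emph{good} if all of this holds. For good $n$, choose $A$ by Lemma~\ref{lem:elim}, with scale $Y=U^2$ and variables $y_0,\ldots,y_K$. For the other $n$, use the candidate and the law of $A$ belonging to one fixed good value. Let $y\in[Y]^{K+1}$ be uniform and independent of $(n,A)$. By property~(\ref{it:A1}), $Q_0$ is independent of $n$, and the law of $n+A(y)$ is close to that of $n$.

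\medskip\noindent\emph{Step 2: the differences of the progression.}
Fix integers $B$ and $W$ with $2^W\ge B$. From here on, the terms $o(1)$ may depend on $B$ and $W$, but implied constants may not. Put $\zeta=Y^{-\mu/4}$, so that $\zeta^{-12}\le U$ and $\zeta^9\ge N^{-\rho}$.

We claim that there is a constant $k>K$, independent of $B$ and $W$, with the following property. W.h.p.\ there are $v_1,\ldots,v_k\in[U]$, depending only on $(n,A)$, such that the integers $\Delta_j=v_jQ_j$ ($j\le K$) and $\Delta_j=v_jQ_0$ ($j>K$) satisfy
\begin{equation}\label{eq:D1}
\norm{(\Delta_j\beta-1)2^{-W}}\le\zeta\qquad(1\le j\le k),
\end{equation}
and such that for each $l$ with $|l-\lambda|\le\rho L$ there is $j>K$ with
\begin{equation}\label{eq:D2}
\norm{(\Delta_j\beta-1)2^{\lambda-l-1}}\le\zeta^{1/2}.
\end{equation}

For $1\le j\le K$, property~(\ref{it:A3}) and the Erd\H os--Tur\'an inequality show that the numbers $vQ_j\beta2^{-W}$, $v\in[U]$, have discrepancy $O(Y^{-\mu}+2^WY^{-1/4}\log Y)=o(\zeta)$. This gives $v_1,\ldots,v_K$.

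For the remaining differences, fix a candidate $\lambda$, an index $l$ with $|l-\lambda|\le\rho L$, and integers $|m_0|,|m_1|\le\zeta^{-4}$ such that $\theta=m_02^{-W}+m_12^{\lambda-l-1}$ is nonzero. The number $\Theta=\theta Q_02^{-\lambda}$ is a nonzero multiple of $2^{-\max(\lambda+W,l+1)}$. From~\eqref{eq:central} and $Q_0\ll H$ we get $1\le|\Theta|N^{c-1}\le N^{1-\rho}$. Since $Q_0$ is independent of $n$, Lemma~\ref{lem:conc}(a) gives $\PP(\norm{\Theta f'(n)}\le\zeta^9)\le N^{o(1)}\zeta^9$. There are $O(L\zeta^{-8})$ choices. Hence w.h.p.\ $\norm{\theta Q_0\beta}>\zeta^9$ for all the numbers $\theta\ne0$ belonging to $\lambda=\lambda(n)$.

In this case, expand
\[
\frac1U\sum_{v\in[U]}\chi_\zeta\bigl((vQ_0\beta-1)2^{-W}\bigr)\,\chi_\zeta\bigl((vQ_0\beta-1)2^{\lambda-l-1}\bigr)
\]
in a Fourier series and use~\eqref{eq:tent}. The terms with $\theta=0$ are nonnegative and contribute at least $\zeta^2$. The terms with $\max(|m_0|,|m_1|)>\zeta^{-4}$ contribute $O(\zeta^3)$. The others contribute $O(\zeta^{-9}/U)=O(\zeta^3)$. So the average is positive, and some $vQ_0$ satisfies both~\eqref{eq:D1} and~\eqref{eq:D2}, the latter even with $\zeta$ on the right.

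The same $v$ then gives~\eqref{eq:D2} for all $l'\le l$ with $2^{l-l'}\le\zeta^{-1/2}$. Since $\log(1/\zeta)\gg L$, a bounded number of values of $l$ suffices. This proves the claim. When the claim or property~(\ref{it:A3}) fails, or $n$ is not good, we set all $v_j=0$. This event has probability $o(1)$ and is disregarded below.

For $t\in\{0,\ldots,B\}^k$, put
\[
x_t=n+A(y)+t_1\Delta_1+\cdots+t_k\Delta_k.
\]
This arises from $n+A(y)$ by shifting $y$ by a vector of size $O(BU)=o(Y)$ that is independent of $y$. So for each $t$, the law of $x_t$ is close to that of $n$, and
\begin{equation}\label{eq:avg}
\EE F(n)=\EE\,\EE_{t\in[B]^k}F(x_t)+o(1).
\end{equation}

\medskip\noindent\emph{Step 3: the digits outside the window.}
The \emph{window} consists of the digits $(1,\ell,l)$ with $\lambda\le l<\lambda+W$. Fix $t\in[B]^k$, and let $t^{(j)}$ be $t$ with $t_j$ replaced by $0$. To each digit outside the window we assign an index $j$, not depending on $t$, and we compare the values of the digit at $x_t$ and $x_{t^{(j)}}$.

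For a far digit $(i,\ell,l)$, let $j\le K$ be given by property~(\ref{it:A2}) for $p=2^{-l-1}P_{i,\ell}$. Consider a line through integer points of $[0,2Y]^{K+1}$, parallel to the $j$-th axis. On this line $p(A(y))=I(y_j)+\text{const}+O(1/Y)$, where $I$ is an integer polynomial of degree at most $D$. By~\eqref{eq:taylor}, the function
\[
\psi(y_j)=2^{-l}f_i(n+\ell+A(y))-2I(y_j)
\]
has oscillation $O(1)$ on $[0,2Y]$. Since $\psi^{(D)}$ is monotone, $\psi$ is monotone on each of at most $2^D$ intervals. Hence $\floor\psi$ has $O(1)$ jumps.

At integer points, the digit equals $(-1)^{\floor\psi}$. The integers $x_t$ and $x_{t^{(j)}}$ correspond to points of such a line at distance at most $BU$. So the two values of the digit differ with probability $O(B/U)$. Summed over the $O(L)$ far digits, this is $o(1)$.

For a near digit, \eqref{eq:central} gives $N^{-1}\le2^{-l}f''\le N^{-4\rho+o(1)}$. This has two consequences. First, by~\eqref{eq:vdc} with $k=2$, the numbers $2^{-l}f(n+\ell)$ have discrepancy $O(N^{-\kappa'})$ modulo $1$, for some $\kappa'>0$. Second,
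\begin{equation}\label{eq:linear}
2^{-l}\bigl(f(x')-f(x)\bigr)=(x'-x)2^{\lambda-l}\beta+O(N^{-\rho})\qquad(n\le x,x'\le n+O(H)).
\end{equation}
With $j$ as in~\eqref{eq:D2}, we obtain
\[
2^{-l}f(x_t+\ell)-2^{-l}f(x_{t^{(j)}}+\ell)\equiv t_j2^{\lambda-l}+O(B\zeta^{1/2})\pmod2.
\]
If $l<\lambda$, then $t_j2^{\lambda-l}$ is even. So the two values of the digit can differ only if
\[
\norm{2^{-l}f(x_t+\ell)}\ll
\begin{cases}B\zeta^{1/2},&l<\lambda,\\B\zeta^{1/2}+B2^{\lambda-l},&l\ge\lambda+W.\end{cases}
\]
By the discrepancy bound, the integers in $(N,2N]$ that satisfy such an inequality in place of $x_t$, for some candidate $\lambda$ and some near digit, have proportion $O(B2^{-W})+o(1)$. The same bound therefore holds for the probability that $x_t$ is one of them.

Let $b_j(t)$ be the product of the digits with assigned index $j$, evaluated at $x_{t^{(j)}}$. This function does not depend on $t_j$. We have shown that, for each $t$,
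\begin{equation}\label{eq:factor}
F(x_t)=b_1(t)\cdots b_k(t)\prod_{\ell\in S_1}g_W\bigl(2^{-\lambda}f(x_t+\ell)\bigr)
\end{equation}
with probability $1-O(B2^{-W})-o(1)$.

\medskip\noindent\emph{Step 4: the window.}
Put $z=2^{-\lambda}f(n)+A(y)\beta$. By~\eqref{eq:linear} and~\eqref{eq:D1},
\[
2^{-\lambda}f(x_t+\ell)\equiv z+\ell\beta+t_1+\cdots+t_k+O(2^WB\zeta)\pmod{2^W}.
\]
The discrepancy bound from Step~3 shows that w.h.p.\ the error term does not affect the integer part. The last product in~\eqref{eq:factor} then equals $G^{S_1}_{W,\beta}(z+t_1+\cdots+t_k)$. From~\eqref{eq:avg} we get
\[
|\EE F(n)|\le\EE\,\Omega(z,\beta)+O(B2^{-W})+o(1).
\]

As $y_1$ runs through $[Y]$ with everything else fixed, $2^{-W}z$ has discrepancy $o(1)$ modulo $1$, by property~(\ref{it:A3}). Moreover, $\Omega(\cdot,\beta)$ is a step function with at most $T2^W$ jumps per period. Hence $\EE\,\Omega(z,\beta)=\EE\,\overline\Omega(\beta)+o(1)$.

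For each candidate $\lambda$, the function $2^{-\lambda}f'$ maps $[N,2N]$ onto an interval $I_\lambda$ whose length tends to infinity. Its derivative is $o(1)$ and varies by a bounded factor. By Lipschitz continuity, a change of variables and Lemma~\ref{lem:unif},
\[
\EE\,\overline\Omega(\beta)\le\sum_\lambda\EE\,\overline\Omega\bigl(2^{-\lambda}f'(n)\bigr)\ll\sum_\lambda\frac1{|I_\lambda|}\int_{I_\lambda}\overline\Omega+o(1)\ll\omega(B)+o(1).
\]
Thus $\limsup|\EE F(n)|\ll\omega(B)+B2^{-W}$. Since $k$ does not depend on $B$ or $W$, we may let $W\to\infty$ and then $B\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:1} and~\ref{thm:2}]
\emph{Sufficiency.} By Fourier expansion on $\{0,1\}^{rT}$, we have to show that $F$ has mean value zero, or logarithmic mean value zero, whenever the sets $S_i$ are not all empty. Van der Corput's inequality holds for both kinds of mean, so it is enough to prove this for $F(n)F(n+h)$ with $h\ge T$. We may therefore assume that all $|S_i|$ are even. After deleting some of the functions and renumbering, we may also assume that $S_1\ne\emptyset$. The growth condition on $f_r$ is inherited by $f=f_1$.

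Let $f(x)/(x\log x)\to\infty$. It suffices to show that $\sum_{N<n\le2N}F(n)=o(N)$. Every sequence of values of $N$ tending to infinity has a subsequence on which $f(N)=N^{c+o(1)}$ for some $c\ge1$. If $c>1$, we apply Proposition~\ref{prp:fast}. If $c=1$, let $I=f'([N,2N])$, so that $|I|\asymp Nf''(N)\to\infty$ by Lemma~\ref{lem:f}. Proposition~\ref{prp:slow} and Lemma~\ref{lem:unif} give
\[
\frac1N\sum_{N<n\le2N}F(n)\ll\frac1{|I|}\int_I|\Gamma_{S_1}(\beta)|\,d\beta+o(1)=o(1).
\]

For the remaining assertions, let $V(x)=x$ or $V(x)=\log x$, according to the kind of mean. If $f(x)=x^{1+o(1)}$, then Proposition~\ref{prp:slow}, summed over dyadic intervals and followed by partial summation, gives
\begin{equation}\label{eq:V}
\sum_{n\le N}F(n)V'(n)=\int_{x_1}^N\prod_{i=1}^r\Gamma_{S_i}\bigl(f_i'(x)\bigr)V'(x)\,dx+o(V(N)),
\end{equation}
where $x_1$ is a large constant.

In the Hardy case, let $f(x)/(x\log\log x)\to\infty$. If the exponent of $f$ exceeds $1$, then $F$ has mean value zero by Proposition~\ref{prp:fast}, and hence also logarithmic mean value zero. Otherwise we use~\eqref{eq:V}. The substitution $\beta=f'(x)$ turns $dx/x$ into $w(\beta)\,d\beta$, where $w=1/(xf''(x))$ is monotone. By l'H\^opital's rule, $f''(x)\,x\log x\to\infty$, so $\max w=o(\log N)$ on the range of integration. Splitting this range into intervals of length $B$, we obtain from Lemma~\ref{lem:unif}
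\[
\int|\Gamma_{S_1}|\,w\le\omega(B)\int w+O(B\max w)=(\omega(B)+o(1))\log N.
\]
Letting $B\to\infty$ proves logarithmic normality.

\emph{Necessity.} Both kinds of normality pass to the last coordinate, so we may assume that $r=1$. Suppose that the relevant growth condition fails.

First let $f(x)/x\to\infty$, which is automatic in Theorem~\ref{thm:2}. By Lemma~\ref{lem:f} and l'H\^opital's rule, we have $f'\to\infty$ and $0<f''\ll V'/V$. Take $S_1=\{0,1\}$ and write $\Gamma=\Gamma_{S_1}$. At integers, $\Gamma$ is the autocorrelation of the Thue--Morse sequence, which satisfies Mahler's recurrence~\cite{M}
\[
\Gamma(0)=1,\qquad\Gamma(2d)=\Gamma(d),\qquad\Gamma(2d+1)=-\tfrac12\bigl(\Gamma(d)+\Gamma(d+1)\bigr).
\]
Thus $\Gamma(2^j)=-1/3$ and $\Gamma(3\cdot2^j)=1/3$.

Suppose that $F$ has a mean value $\alpha$ with respect to the weights $V'$. Fix $\eta>0$, and define $N'$ by $V(N')=(1+\eta)V(N)$. On $[N,N']$, the function $f'$ varies by $O(\eta)$. Subtracting~\eqref{eq:V} at $N$ from~\eqref{eq:V} at $N'$, we find
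\[
\alpha=\Gamma(f'(N))+O(\eta)+o(1).
\]
Choosing $N$ with $f'(N)=2^j$ gives $\alpha=-1/3$, while $f'(N)=3\cdot2^j$ gives $\alpha=1/3$. This contradiction shows that the frequencies of the words of length two do not all exist.

There remains the Hardy case with $f'\to\alpha\in[0,\infty)$. Fix $T$, and write $f(n+\ell)=z_\ell+\ell\alpha$ for $\ell<T$. For large $n$, the numbers $z_\ell$ are monotone in $\ell$ and lie in an interval of length $o(1)$. This interval contains at most one discontinuity of $z\mapsto(\floor{z+\ell\alpha})_{\ell<T}$. So the word of length $T$ at position $n$ is a prefix of one word of the form $(\mathbf t(\floor{z+\ell\alpha}))_{\ell<T}$, followed by a suffix of another.

There are $O(T^2)$ words of this form, since the vector $(\floor{z+\ell\alpha}-\floor z)_{\ell<T}$ takes $O(T)$ values and $\mathbf t$ has $O(T)$ subwords of length $\floor{\alpha T}+2$. Hence only $O(T^5)$ words of length $T$ occur infinitely often. For large $T$, this rules out both kinds of normality.
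\end{proof}

\begin{remark}
By Theorem~\ref{thm:1}, the sequence $n\mapsto\mathbf t(\floor{n\log^kn})$ is normal exactly for $k>1$, and logarithmically normal exactly for $k>0$. Some upper restriction on the growth is necessary, since $\mathbf t(2^n)$ is constant, but we have not located an upper threshold. Our theorems also leave open the joint normality for functions of comparable size, such as $x^c$ and $3x^c$.
\end{remark}

\end{document}
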